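\documentclass{amsart}

\usepackage{amsfonts, amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\der}{\Rightarrow^*}

\begin{document}
\title{Hyperbolic Groups with Context-Free Co-Word Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider which negatively curved groups are co-context-free, meaning
that the words not representing the identity form a context-free
language. We prove that a word-hyperbolic group is co-context-free
exactly when it is virtually free; in particular, closed hyperbolic
surface groups are not co-context-free. The same characterisation holds
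for every finitely generated acylindrically hyperbolic group which is
finitely presented or has a bound on the orders of its finite subgroups.
The proof cuts a pushdown computation, as it reads a long power of one
group element, into a popping part and a pushing part. From this it
extracts a relation which is incompatible with negative curvature.
\end{abstract}

\maketitle

\section{Introduction}

The words representing the identity in a finitely generated group form a
language, its \textit{word problem}. By the work of Muller and Schupp
\cite{MS} and Dunwoody \cite{Dunwoody}, this language is context-free
precisely when the group is virtually free. Holt, Rees, R\"over and
Thomas \cite{HRRT} introduced the larger class of
\textit{co-context-free} groups, in which the complement of the word
problem is context-free. They showed that it is closed under direct
products and under wreath products with virtually free top group, and
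used semilinearity to exclude the polycyclic groups which are not
virtually abelian. The orders of torsion elements in co-context-free
groups have recently been studied in \cite{BBIP}.

The main source of examples is Thompson's group $V$, which Lehnert and
Schweitzer \cite{LS} proved to be co-context-free. Lehnert's conjecture,
in the form given by Bleak, Matucci and Neunh\"offer \cite{BMN}, asserts
that every co-context-free group embeds in $V$. Bleak and
Salazar-D\'iaz \cite{BS} showed that $\Z^2 * \Z$ does not embed in $V$.
The finitely generated subgroups of $V$ have since been described in
terms of actions on context-free graphs by Jaspars \cite{Jaspars} and by
Bodart, D'Angeli, Perego and Rodaro \cite{BDPR}. A grammar for the
co-word problem does not come with such an action, however, so excluding
a group from $V$ does not show that it fails to be co-context-free.

Hyperbolic groups are a natural test case. It is asked in \cite{BMN}
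whether closed hyperbolic surface groups embed in $V$, and behind this
lies the question of whether they are co-context-free at all. We know of
no published result which decides co-context-freeness for these groups,
or for any other one-ended word-hyperbolic group.

Our aim is to settle this question. We prove that a co-context-free
acylindrically hyperbolic group has no one-ended subgroup
(Theorem~\ref{main}). It follows that a word-hyperbolic group, or more
generally a finitely presented acylindrically hyperbolic group, is
co-context-free if and only if it is virtually free. Thus for these
groups the word problem is context-free as soon as its complement is, and
Lehnert's conjecture holds.

The idea at the centre of the proof resembles one in the work of Render and
Kambites on polycyclic monoids \cite[Section~5]{RK}. The net effect of a
stretch of pushdown computation is a sequence of pops followed by a
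sequence of pushes, and they cut the computation where the two meet, at
one of finitely many states. We make a similar cut in a stretch which reads a
long power of a group element $x$. On either side of it, the computation
cannot detect the insertion of certain group elements, and these elements
are described by a finite list of subgroups
(Proposition~\ref{window}). The subgroups take the place of the
attracting and repelling points which $x$ would have if it lay in $V$.

Several ideas are borrowed. We use derivation trees as
triangulations of paths, as in \cite{MS}, and pump marked letters as in
\cite{Ogden}. The plan of the final section, which is to find an element
acting trivially near all attracting and repelling points and then to
produce a commutator of finite order, is modelled on \cite{BS}. To find
the element we use maps of minimal rank, a device familiar from the
theory of synchronizing automata.

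Six sections follow this introduction. Section~\ref{prelim} fixes
notation and recalls the group theory we need. Section~\ref{derivations}
attaches subgroups to derivations, and Section~\ref{forcing} shows how
the choice of input word constrains these subgroups. In
Section~\ref{oneended} we use a one-ended subgroup to make them large,
while Section~\ref{axis} carries out the cut described above.
Section~\ref{hyperbolic} contains the main theorem and its consequences.

\section{Preliminaries}\label{prelim}

We begin with words. Let $G$ be a finitely generated group. Let $\Sigma$
be a finite alphabet with an involution $a \mapsto \bar a$, and let
$v \mapsto [v]$ be a surjective morphism $\Sigma^* \to G$ with
$[\bar a] = [a]^{-1}$. We call $[v]$ the \emph{value} of $v$, and write
$\bar v$ for the formal inverse of $v$. The group is
\emph{co-context-free} if $\{ v \mid [v] \neq 1 \}$ is context-free. This
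property is independent of the choice of generators and passes to
finitely generated subgroups \cite{HRRT}. So we may assume that any
finitely many given elements are represented by letters, and we then use
the same symbol for the letter and the element. We write
$K^g = g^{-1}Kg$.

The \emph{positions} of a word are its two ends and the spaces between
its letters. To \emph{place} a word at $p \in G$ is to assign to each
position the \emph{point} $p[u]$, where $u$ is the prefix ending at that
position. Factors of a placed word inherit a placement.

A \emph{loop} is a non-empty word of value $1$. If $w$ is a loop, a
\emph{$w$-word} is a specified occurrence of a finite factor in
$\cdots www \cdots$. Its \emph{standard placement} is the one obtained by
starting every copy of $w$ at $1$. A $w$-word is \emph{closed} if its
length is a multiple of $|w|$, in which case it has value $1$. If $W$ is
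a finite set of loops, a \emph{$W$-word} is a $w$-word for some
$w \in W$, or the empty word, which also counts as closed. The $W$-words
take only finitely many values.

An infinite finitely generated group is \emph{one-ended} if removing any
finite set from its Cayley graph leaves exactly one infinite component. A
finitely generated group is \emph{accessible} if it is the fundamental
group of a finite graph of groups with finite edge groups and with finite
or one-ended vertex groups. Finitely presented groups are accessible
\cite{Dunwoody}, as are finitely generated groups whose finite subgroups
have bounded order \cite{Linnell}. A finite graph of finite groups has
virtually free fundamental group \cite{KPS}, so an accessible group with
no one-ended subgroup is virtually free.

An isometric action is \emph{acylindrical} if for each $r$ there are $R$
and $n$ such that, given two points at distance at least $R$, at most $n$
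elements move both by at most $r$. We use the following result
\cite[Theorem~1.1]{Osin}.

\begin{theorem}[Osin 2016]\label{osin}
A group acting acylindrically on a hyperbolic space either has bounded
orbits, or is virtually cyclic and contains a loxodromic element, or
contains infinitely many loxodromic elements whose pairs of fixed points
on the boundary are disjoint.
\end{theorem}

A group is \emph{acylindrically hyperbolic} if it has an action of the
third kind. Negative curvature enters the proof of our main theorem only
through the following standard consequence.

\begin{proposition}\label{pingpong}
Let $G$ be acylindrically hyperbolic. Then there are an element $x$ of
infinite order and a proper subgroup $E$, containing $\langle x \rangle$
with finite index, such that for any $u_0, \dots, u_k \in G \setminus E$
we have
$$u_0 x^{n_1} u_1 \cdots x^{n_k} u_k \notin E$$
whenever $|n_1|, \dots, |n_k|$ are all sufficiently large.
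\end{proposition}
\begin{proof}
Let $x$ be loxodromic, let $P$ be its pair of fixed points on the
boundary, and let $E$ be the stabiliser of $P$. By Theorem~\ref{osin},
$E$ and the stabilisers of the two points of $P$ are virtually cyclic. If
$uP$ meets $P$, then $x$ and $uxu^{-1}$ lie in one of these point
stabilisers. They then have a common non-trivial power, so $uP = P$.

Hence $P$ has a neighbourhood $U$ with $u_i U \cap U = \emptyset$ for all
$i$. For large $|n|$, the element $x^n$ maps the complement of $U$ into
$U$, by the north--south dynamics of loxodromic isometries
\cite[Section~8.1]{Gromov}. The displayed product therefore maps $P$
outside $U$.
\end{proof}

\section{Derivations and Their Groups}\label{derivations}

In this section we attach to a derivation a group which records changes
that can be made to the derived word. From here until the end of
Section~\ref{axis}, $G$ is co-context-free. We fix a grammar in Chomsky
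normal form for its co-word problem, with non-terminals $\cN$ and start
symbol $S$.

By a \emph{derivation} we mean a derivation tree for $X \der v$ or for
$X \der vYv'$, where $X, Y \in \cN$ and $v, v' \in \Sigma^*$. The words
$v$ and $v'$ are its \emph{sides}. In the two-sided case the leaf $Y$ is
the \emph{hole}, and the path from the root to the hole is the
\emph{spine}. The \emph{vertices} are the nodes labelled by
non-terminals. Each vertex has two \emph{ends}, the positions where its
yield starts and finishes; a vertex on the spine has one end in each
side.

A \emph{subtree} is the tree below a vertex which is not on the spine. A
\emph{part} is either a subtree, or the portion of the tree between a
vertex and one of its descendants, the two being both on or both off the
spine. A part is itself a derivation, and each of its sides lies in a
side of the whole.

Let $v$ be a side of a derivation, placed so as to run from $p$ to $q$.
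Consider all derivations of the same form, with the same labels at the
root and hole, in which the other side (if any) keeps its value. Let
$A(v)$ be the set of values of their sides corresponding to $v$. We
define $M(v)$ to be the submonoid of $G$ generated by $p A(v) q^{-1}$,
and $K(v)$ to be its group of units. We call $K(v)$ the \emph{group} of
the side.

For a one-sided derivation with root $X$, the set $A(v)$ is
$$A_X = \{ [u] \mid X \der u \}.$$
A \emph{pump} is a derivation $X \der vXv'$ with $[v] = [v'] = 1$. For a
pump, $A(v)$ and $A(v')$ are respectively the monoids
\begin{align*}
L_X &= \{ [u] \mid X \der uXu', \ [u'] = 1 \}, \\
R_X &= \{ [u'] \mid X \der uXu', \ [u] = 1 \}.
\end{align*}

\begin{proposition}\label{basic}
Let $v$ be a placed side of a derivation.
\begin{itemize}
\item[(i)] If a side $u$ of a part lies in $v$, then
$M(u) \subseteq M(v)$, and so $K(u) \subseteq K(v)$.
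\item[(ii)] If $v$ is the left side of a pump, and a spine vertex
labelled $Y$ has its end in $v$ at the point $p$, then
$M(v) = p L_Y p^{-1}$. The same holds for right sides, with $R_Y$.
\item[(iii)] Suppose the derivation is $S \der v$, with $v$ placed at
$1$. If $u$ is a side of a part which is a pump, then $[v] \notin K(u)$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $u$ run from $p$ to $q$. Replace the part by a derivation in which
$u$ becomes $\tilde u$ and the other side keeps its value. This
multiplies the final point of $v$ on the left by $p[\tilde u]q^{-1}$, and
preserves the value of any other side of the whole derivation. This
proves (i).

If the part is a pump then $pA(u)q^{-1}$ is already a monoid, so each
$g \in M(u)$ arises from a single replacement. In the situation of (iii)
the grammar then generates a word of value $g[v]$. Hence
$[v]^{-1} \notin M(u)$, as required.

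For (ii), cut the pump into $X \der v_1 Y v_1'$ and $Y \der v_2 X v_2'$.
Inserting derivations at $Y$ gives
$[v_1] L_Y [v_1]^{-1} \subseteq L_X$. Composing the two pieces in the
other order gives $[v_2] L_X [v_2]^{-1} \subseteq L_Y$. Since
$[v_1 v_2] = 1$, equality holds. Right sides are treated in the same way.
\end{proof}

The next observation is an analogue of the cut of \cite{RK} in a
derivation tree. A pushdown automaton simulating the grammar pushes a
symbol on passing to a left child, and pops it on passing to the
corresponding right child. The statement thus says that pops precede
pushes. In it we count the hole as a letter lying between the two sides.

\begin{proposition}\label{split}
Let $u$ be a non-empty factor of a side of a two-sided derivation. Call
the maximal subtrees with yield inside $u$ the \emph{pieces} of $u$. The
parent of a piece which is a right child starts before $u$, and the
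parent of a piece which is a left child finishes after $u$. The pieces
which are right children all precede those which are left children.
\end{proposition}
\begin{proof}
The parent of a piece shares an end with it and does not lie inside $u$,
which gives the first assertion. If a left child preceded a right child,
then the yields of their parents would overlap without either containing
the other. This is impossible in a tree.
\end{proof}

Let $c$ be a loop and $W$ a finite set of loops. A \emph{$(c,W)$-pump} is
a pump whose sides are designated \emph{active} or \emph{passive}, at
least one being active. Each active side must be a non-empty closed
$c$-word, and each passive side a closed $W$-word. Stacking copies of
such a pump gives another with the same groups, so we may always assume
that the active sides are as long as we wish. We need the following
variant of Ogden's lemma.

\begin{proposition}\label{blocks}
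Given $c$, $W$ and an integer $\ell$, there is an integer $s \geq 2$ with
the following property. Suppose that each side of a derivation is either
a $W$-word, or a factor of a word in which \emph{blocks} $c^s$ alternate
with \emph{gaps}, each gap being a product of at most $\ell$ letters and
$W$-words. If some side contains a whole block, then some part is a
$(c,W)$-pump, each of whose active sides lies in a block.
\end{proposition}
\begin{proof}
Among the subtrees and the parts between spine vertices, pass to a
smallest one containing a whole block. Removing its root shows that each
of its sides is a product of at most two words containing no whole block.
So its sides can be cut into a number of segments bounded independently
of $s$, each a letter, a $W$-word or a factor of a block.

Colour each position by the segment of the next letter, together with its
residue modulo the length of the loop (if any) belonging to that segment.
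Give the last position of each side a colour of its own. The number of
colours is bounded independently of $s$.

Mark the letters of a whole block, and descend from the root, always
choosing a child with at least half of the marked letters. The number of
marked letters takes at least $\log_2 s$ values along this path. For
large $s$, two vertices with different numbers have the same label and
the same pair of colours at their ends. Each side of the part between
them is empty or is a closed word inside one segment, and some side
contains a marked letter. We declare the non-empty sides lying in blocks
to be active.
\end{proof}

\section{Forced Families of Subgroups}\label{forcing}

In this section we develop a way of constraining the groups of a
derivation by choosing its yield. Some care is needed, because the
grammar may match a word we have chosen against a distant part of the
input.

By a \emph{family} we mean a set of subgroups of $G$ which is closed
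under passing to larger subgroups. A family $\cP$ is \emph{forced} if for
every finite set $W$ of loops there is a loop $w$ such that every
$(w,W)$-pump has an active side whose group, in the standard placement,
lies in $\cP$. We call $w$ a \emph{test} for $\cP$ against $W$. The
family of all subgroups is clearly forced.

\begin{proposition}\label{omit}
If $\cP$ is forced and $g \neq 1$, then some member of $\cP$ does not
contain $g$.
\end{proposition}
\begin{proof}
Let $w$ be a test against the empty set, and let $[u] = g$. By
Proposition~\ref{blocks}, for suitable $s$ a derivation $S \der w^s u$
contains a $(w,\emptyset)$-pump with its active sides in $w^s$. Now apply
Proposition~\ref{basic}(iii).
\end{proof}

The definition allows both sides of a pump to be active. The next result
shows that we can disregard this possibility when looking for tests. Call
a loop $c$ a \emph{weak test} for $\cP$ against $W$ if the following
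holds. Whenever one side of a derivation is a $c$-word containing a whole
copy of $c$, and the other side (if any) is a $W$-word, the group of the
first side in its standard placement lies in $\cP$.

\begin{proposition}\label{weak}
A family which has a weak test against every finite set of loops is
forced.
\end{proposition}
\begin{proof}
Let $\cP$ be the family, and let $W$ be given. For $j = 1,2,3$ in turn,
choose a weak test $c_j$ against $W \cup \{ c_i \mid i < j \}$. Put
$$\ell = 2 \max_j |c_j|, \qquad r = 15 \ell^2, \qquad
w = c_1^r c_2^r c_3^r.$$
Suppose that there is a $(w,W)$-pump, with long active sides, in which no
active side has its group in $\cP$. Divide the active sides into the
factors $c_j^r$, which we call \emph{zones} of \emph{kind} $j$; the first
and last on a side may be incomplete. Regard a passive side as a single
zone of kind $0$.

A $c_j$-word of length at least $\ell$ contains a whole copy of $c_j$. So
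by Proposition~\ref{basic}(i), a subtree inside a zone of non-zero kind
yields fewer than $\ell$ letters.

Next consider a two-sided part whose sides lie in zones of kinds $i < j$.
For the same reason, its side of kind $j$ has length less than $\ell$.
Removing the steps of its spine which produce letters on that side leaves
at most $\ell$ stretches. If $i \neq 0$ then each stretch produces fewer
than $\ell$ letters on the side of kind $i$, since the empty word is a
$W$-word. We conclude that
\begin{itemize}
\item[$(*)$] if the two sides of a part lie in zones of different kinds,
then each side of non-zero kind has length less than $\ell^2$.
\end{itemize}

We claim that every subtree in an active side yields at most $4\ell^2$
letters. By induction applied to its children it yields at most
$8\ell^2 < r$, so it meets at most two zones. We have dealt with the case
of one zone. If it meets two, the lowest vertex meeting both yields fewer
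than $2\ell$ letters. The part of the subtree above that vertex yields
fewer than $2\ell^2$ by $(*)$, and the claim follows.

If one side of the pump is passive, the claim gives a stretch of the
spine whose active side lies in one zone and has length at least
$r - 8\ell^2$. This contradicts $(*)$.

So both sides are active. Number the zones of each side consecutively
from left to right, so that number and kind agree modulo $3$. As we
descend the spine, let $a$ and $b$ be the numbers of the zones containing
the next letters to be produced on the left and on the right. Each step
increases $a-b$ by $0$ or $1$. For a suitable $k$, consider the stretch
from the last vertex with $a-b = 3k$ to the first with $a-b = 3k+3$. It
consists of three single steps and two parts to which $(*)$ applies, so
it produces at most $14\ell^2$ letters on each side. But one of $a$ and
$b$ changes at least twice, so it produces a complete zone. This is a
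contradiction.
\end{proof}

\begin{corollary}\label{filter}
If $\cP_1$ and $\cP_2$ are forced and $g \in G$, then the family
$\{ K \in \cP_1 \mid K^g \in \cP_2 \}$ is forced.
\end{corollary}
\begin{proof}
Given $W$, choose a test $c_2$ for $\cP_2$ against $W$, a test $c_1$ for
$\cP_1$ against $W \cup \{c_2\}$, and a word $u$ of value $g$. Let $s_1$
be given by Proposition~\ref{blocks} for $c_1$, $W \cup \{c_2\}$ and
$2|u|+1$. Then let $s_2$ be given by it for $c_2$, $W$ and
$2|u| + s_1|c_1|$. We show that $w = c_1^{s_1} u c_2^{s_2} \bar u$ is a
weak test.

Take a derivation as in the definition of a weak test, and let $K$ be the
group of the $w$-word. With the copies of $c_1^{s_1}$ as blocks,
Propositions~\ref{blocks} and~\ref{basic}(i) show that $K$ contains a
member of $\cP_1$. With the copies of $c_2^{s_2}$ as blocks, all of which
start at $g$, they show that $K$ contains $g K_2 g^{-1}$ for some
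$K_2 \in \cP_2$.
\end{proof}

\section{One-Ended Subgroups}\label{oneended}

In this section we suppose that $G$ has a one-ended subgroup $Q$, and
show that the groups of derivations can be forced to be large. We assume
that $\Sigma$ contains a generating set for $Q$, which includes an
element $y$ of infinite order unless $Q$ is a torsion group. An
\emph{extreme} element of a set of integers is a greatest or least
element.

\begin{proposition}\label{large}
For every $\kappa \geq 1$, the family of subgroups with more than
$\kappa$ elements is forced.
\end{proposition}
\begin{proof}
Fix $W$. By Proposition~\ref{weak} it suffices to find a weak test. We
first examine an arbitrary placed side $v$ with $|K(v)| \leq \kappa$, in
a derivation whose other side (if any) is a $W$-word.

Call a non-empty factor of $v$ a \emph{bracket} if it consists of the
letters of $v$ lying below some vertex. The word $v$ is a bracket, each
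bracket of length at least $2$ is the product of two shorter ones, and
brackets with a letter in common are nested. Each bracket $u$ is a side
of a subtree or of the part between a spine vertex and the hole; we fix
one such part for each bracket. As $W$-words take finitely many values,
the sets $A(u)$ belong to a finite collection $\cA$ depending only on the
grammar and $W$. If $u$ runs from $p$ to $q$ then
\begin{equation}\label{bracket}
p^{-1}q \in A(u) \qquad \text{and} \qquad p A(u) q^{-1} \subseteq M(v).
\end{equation}

If brackets from $p$ to $q$ and from $p$ to $q'$ have the same set in
$\cA$, then \eqref{bracket} puts both $q'q^{-1}$ and its inverse in
$M(v)$. The same argument applies to brackets with a common final point.
Hence
\begin{itemize}
\item[$(**)$] each element of $G$ is joined by brackets to at most
$2\kappa|\cA|$ elements.
\end{itemize}

\smallskip\noindent\emph{The torsion case.}
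Suppose that $Q$ is a torsion group and that all points of $v$ lie in
$Q$. Then $M(v) \cap Q \subseteq K(v)$, so by \eqref{bracket} the set
$A(u) \cap Q$ is finite for every bracket $u$. There is thus a constant
$\rho \geq 1$, independent of $v$, which bounds the distance in the
Cayley graph of $Q$ between the ends of any bracket.

Take a bi-infinite geodesic $\gamma$ in this graph with $\gamma(0) = 1$.
Since $Q$ is one-ended, some path from $\gamma(2\rho+1)$ to
$\gamma(-2\rho-1)$ avoids the closed ball of radius $2\rho$ about $1$.
Let $c$ be the loop which starts at $1$, follows $\gamma$ to this path,
traverses it, and returns to $1$ along $\gamma$. Its positions fall
cyclically into four arcs, namely $\gamma[-\rho,\rho]$,
$\gamma(\rho,2\rho]$, the chosen path, and $\gamma[-2\rho,-\rho)$.
Opposite arcs are more than $\rho$ apart.

If $v$ is a $c$-word, number the successive arcs along it by consecutive
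integers. The numbers at the ends of a bracket cannot differ by $2$, so
by induction on length they differ by at most $1$. Thus $v$ contains no
whole copy of $c$, and $c$ is a weak test.

\smallskip\noindent\emph{The remaining case.}
We first construct many disjoint paths parallel to $\langle y \rangle$.
Let $\Delta \subseteq Q$ be a non-empty finite union of cosets
$\langle y \rangle q$. The edges leaving $\Delta$ in the Cayley graph of
$Q$ lie in finitely many $\langle y \rangle$-orbits, and hence so do the
components of $Q \setminus \Delta$. As $Q$ is not virtually cyclic, some
component is infinite. By one-endedness it has infinitely many boundary
edges, two of which lie in the same orbit. So it is invariant under some
$y^e$ with $e > 0$, and contains a path from a point $q$ to $y^e q$.

Start with $\Delta = \langle y \rangle$, and repeatedly enlarge $\Delta$
to include the path just found. For any $D$ we obtain non-empty words
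$u_k$ and $y_k$, for $1 \leq k \leq D$, such that $[u_k y_k \bar u_k]$ is
a positive power of $y$ and the paths $y_k$, placed at $[u_k]$, have
pairwise disjoint $\langle y \rangle$-orbits. Replacing the $y_k$ by
powers, we may assume that $[u_k y_k \bar u_k] = y^e$ for all $k$. For
$n$ a multiple of $e$, let
$$c = \prod_{k=1}^{D} y^n \, u_k \, (\bar y_k)^{n/e} \, \bar u_k.$$
We call the factors $y^n$ \emph{ascents} and the factors
$(\bar y_k)^{n/e}$ \emph{descents}. Both are \emph{runs}, and the other
factors are \emph{links}. The end positions of a run belong to the run.

The point at each position can be written $y^h \sigma$, where $\sigma$
lies in a finite set independent of $n$. We call $h$ the \emph{height}.
On an ascent $\sigma = 1$, on a link $h$ is constantly $0$ or $n$, and on
a descent $h$ drops by $e$ at the end of each copy of $\bar y_k$.

Suppose that $v$ is a $c$-word containing a whole copy of $c$. If a
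bracket $u$ runs from $y^h\sigma$ to $y^{h'}\sigma'$, let
$C = \{ j \mid \sigma^{-1} y^j \sigma' \in A(u) \}$. By \eqref{bracket}
we have $h'-h \in C$, and $y^{j-(h'-h)} \in M(v)$ for all $j \in C$.
Since $K(v)$ is finite, $M(v)$ cannot contain both a positive and a
negative power of $y$. So $h'-h$ is extreme in $C$. It follows that
$|h'-h| \leq \rho$ for some $\rho \geq e$ independent of $n$ and $v$. If
both ends lie on ascents then $|h'-h| \leq \rho_0$, where $\rho_0 \geq 1$
is also independent of $D$. We choose $D > 4\rho_0\kappa|\cA|$, and then
take $n$ large.

We work inside a smallest bracket containing a whole copy of $c$. It
meets at most three copies, and so at most $12D$ runs and links. Let
$V_1, \dots, V_D$ be the descents of the whole copy. The \emph{exit} of a
letter in a run is the smallest bracket which contains the letter and
does not lie inside the run. It has one end outside the run. Its other
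end is shared with a bracket inside the run which contains the letter.

For each run or link $U \neq V_k$, consider the brackets joining $V_k$ to
$U$. Let $I(k,U)$ be the smallest interval containing the heights of
their ends in $U$. The exits of the letters of $V_k$ show that each
integer in $[0,n]$ is within $3\rho$ of some $I(k,U)$. If $U$ is a link
then $I(k,U)$ has at most one element. If $U$ is a descent then $I(k,U)$
has length at most $2\rho$. Indeed, the brackets in question are nested,
and on passing to a smaller one the heights of the two ends move in
opposite directions, while staying within $\rho$ of each other.

So for each $k$, all but boundedly many integers in $[0,n]$ are interior
to $I(k,U)$ for some ascent $U$, the bound being independent of $n$. As
$n$ is large, one integer $h$ has this property for every $k$.

Given $k$, take such an ascent $U$, and consider its letter from height
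$h$ to height $h+1$. There are two nested brackets joining $U$ to $V_k$,
of which only the larger contains this letter. The exit of the letter
lies inside the larger, so it leaves $U$ in the direction of $V_k$. It
therefore overlaps the smaller bracket, and so contains it. Hence the
exit joins a point of $V_k$ to one of the $2\rho_0$ points $y^j$ with
$h - \rho_0 < j \leq h + \rho_0$. The descents $V_k$ have pairwise
disjoint sets of points, so this contradicts $(**)$. Thus $c$ is a weak
test.
\end{proof}

\section{Splitting Along an Axis}\label{axis}

We now apply Proposition~\ref{split} to the powers of a letter $x$ which
represents an element of infinite order. The first task is to list the
subgroups which can appear on either side of the cut.

For $Y \in \cN$ let $C_Y = \{ j \in \Z \mid x^j \in A_Y \}$. The
\emph{basic monoids} are the monoids $L_Y$ and $R_Y$, together with the
monoids $M_{Y,j}$ generated by $A_Y x^{-j}$ for $j$ extreme in $C_Y$.
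Their groups of units are the \emph{basic groups}. There are finitely
many of these. Hence for a sufficiently divisible $d \geq 1$, the element
$t = x^d$ has the following properties for both signs $\epsilon = \pm 1$:
\begin{itemize}
\item[(a)] a basic monoid containing $x^{\epsilon e}$ for some $e > 0$
contains $t^\epsilon$;
\item[(b)] if $H$ is a basic group and $H \subseteq H^{x^{\epsilon e}}$
for some $e > 0$, then $H \subseteq H^{t^\epsilon}$;
\item[(c)] if $|C_Y| \geq 2$, then $d$ is a multiple of some non-zero
difference of elements of $C_Y$.
\end{itemize}
A \emph{type} is a subgroup of the form
$$\bigcup_{k \in \Z} H^{x^r t^k},$$
where $r \in \Z$ and $H$ is a basic group such that $t \notin H$ and
$H \subseteq H^{t^\epsilon}$ for some sign $\epsilon$. There are finitely
many types. Each is normalised by $t$, and by (a) each meets
$\langle x \rangle$ trivially.

\begin{proposition}\label{window}
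For every finite set $\Phi \subseteq G$ there is an integer $m \geq 1$
with the following property. Given a forced family $\cP$ and an integer
$N \geq 1$, let $\cQ(\cP,\Phi,N)$ consist of the subgroups $K$ such that
either $t \in K$, or there are an integer $i_0$ and types
$T_+, T_- \in \cP$ with
$$\Phi \cap T_\epsilon \subseteq K^{t^i} \quad \text{whenever }
|i| \leq N \text{ and } \epsilon(i-i_0) \geq m.$$
Then $\cQ(\cP,\Phi,N)$ is forced.
\end{proposition}
\begin{proof}
Let $\rho_0 \geq 1$ bound the absolute values of the extreme elements of
the sets $C_Y$, and put $\lambda = (3|\cN|+1)\rho_0$. Since $\Phi$ is
finite, there is $m_0 \geq 0$ such that
\begin{equation}\label{depth}
\Phi \cap \bigcup_{k \in \Z} H^{x^r t^k} \subseteq H^{x^r}
\end{equation}
whenever $H$ is basic, $H \subseteq H^{t^\epsilon}$ and
$\epsilon r \geq m_0$. We set $m = m_0 + \lambda + \rho_0 + 1$.

Write $\cQ = \cQ(\cP,\Phi,N)$. Given $W$, choose a test $c$ for $\cP$
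against $W$, and put $\rho = \rho_0 |\cN| |c|$. Let $n$ be a multiple of
$d$ exceeding $dN + \lambda + \rho$, and let $s$ be given by
Proposition~\ref{blocks} for $c$, $W$ and $2n$. We shall show that
$$w = x^n \, c^s \, \bar x^{2n} \, c^s \, x^n$$
is a test for $\cQ$ against $W$.

In $\cdots www \cdots$, blocks $c^s$ alternate with \emph{runs} $x^{2n}$
and $\bar x^{2n}$. We call the positions of the runs, including their
ends, \emph{axial}. An axial position at the point $x^h$ has
\emph{height} $h$. The positions of a block starting at $x^{\pm n}$ have
height $\pm n$.

Take a $(w,W)$-pump with long active sides. If a part contains a whole
block, then Propositions~\ref{blocks} and~\ref{basic}(i) show that
\begin{itemize}
\item[$(\dagger)$] some side of the part lies in an active side, and has
a group containing $x^{\pm n} K_0 x^{\mp n}$ for some $K_0 \in \cP$.
\end{itemize}
Let $v$ be an active side, and write $M = M(v)$ and $K = K(v)$. We claim
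that either $K \in \cQ$ or $K$ is a type. This will complete the proof.
Indeed, if the groups of all active sides are types, then they are
normalised by $x^n$, so by $(\dagger)$ one of them lies in $\cP$; and a
type lying in $\cP$ clearly lies in $\cQ$. In proving the claim we may
assume that $t \notin K$.

First consider a subtree in $v$, with root labelled $Y$, whose ends are
axial and have heights $h$ and $h+j$. Then $x^{j'-j} \in M$ for all
$j' \in C_Y$. If $j$ were not extreme in $C_Y$, the monoid generated by
these elements would be a group, and by (c) it would contain $t$. So $j$
is extreme, and in particular $|j| \leq \rho_0$.

Next we show that the heights of the ends of every subtree in $v$ differ
by at most $\rho$. In a smallest counterexample, the heights of the ends
of each vertex differ by at most $2\rho < 2n$. They are therefore equal
for vertices with no axial end. So the root has exactly one axial end.
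Any vertex with exactly one axial end, other than a leaf, has exactly one
child of the same sort, with its axial end on the same side. We follow
these children down to a leaf, whose ends have equal heights.

Along this path the non-axial end has constant height, so it occupies at
most $|c|$ points. The height of the axial end changes by at most
$\rho_0$ at each step, so it takes more than $|\cN||c|$ values. Hence two
vertices on the path have the same label $X$, the same non-axial point,
and different axial heights. The part between them has one side of value
$1$. Its other side joins axial positions and has value $x^{\epsilon e}$
for some $e > 0$. Deleting the part shows that $x^{-\epsilon e} \in M$.
Also $x^{\epsilon e}$ lies in $L_X$ or $R_X$, as appropriate, and by (a)
so does $t^\epsilon x^{\epsilon e}$. This gives $t^\epsilon \in M$. Thus
$t \in K$, a contradiction.

We now make the cut. Apply Proposition~\ref{split} to a whole run
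$x^{2n}$ in $v$. Its pieces have length at most $\rho_0$. There is a
height $h_0$ such that the pieces below $h_0$ are right children and
those above are left children. Let $i_0$ be an integer in $[-N,N]$ as
near as possible to $h_0/d$.

Suppose that $i_0 < N$, so that $h_0 \leq d(i_0+1)$. More than $3|\cN|$
pieces start at heights $h$ with
$$d(i_0+1) \leq h < d(i_0+1) + \lambda.$$
Their parents start at the same heights and finish after the run, so they
are nested. Since $|h| + \rho < n$, a parent off the spine finishes in
the interior of a later run. It therefore contains a whole block, and if
its label is $Y$ then its yield has value $x^j$ with $j$ extreme in
$C_Y$. Consequently two of the parents, starting at heights $h$ and $h+e$
with $e > 0$, have the same label $Y$, and either both lie on the spine
or both lie off it with the same $j$.

If they lie on the spine, Proposition~\ref{basic}(ii) gives
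$$K = x^h H x^{-h} = x^{h+e} H x^{-h-e}$$
for a basic group $H$. By (b), $t$ normalises $H$, so $K$ is a type.

If they lie off the spine, the part between them has the form
$Y \der x^e Y u$ with $[u] = x^{-e}$. Thus
$x^e A_Y x^{-e} \subseteq A_Y$. The group of units $H$ of $M_{Y,j}$
therefore satisfies $H \subseteq H^{x^e}$, and so $H \subseteq H^t$. The
group of the yield of the larger parent is $x^h H x^{-h}$, and is
contained in $K$. It follows that
$$T_+ = \bigcup_{k \in \Z} H^{x^{-h} t^k}$$
is a type, and $(\dagger)$ applied to this parent shows that
$T_+ \in \cP$. For $i - i_0 \geq m$ we have $di - h \geq m_0$, so that
\eqref{depth} gives
$$\Phi \cap T_+ \subseteq H^{x^{di-h}} \subseteq K^{t^i}.$$

If $i_0 > -N$, we argue in the same way with the pieces finishing at
heights $h$ such that $d(i_0-1) - \lambda < h \leq d(i_0-1)$. Either $K$
is a type, or we obtain a part $Y \der u Y x^e$ with $[u] = x^{-e}$. In
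the latter case the corresponding basic group satisfies
$H \subseteq H^{t^{-1}}$ and $x^{h-j} H x^{j-h} \subseteq K$. For
$i - i_0 \leq -m$ we have $di - h + j \leq -m_0$, which yields the
required type $T_-$.

Finally, if $i_0 = \pm N$ then the inclusions for one sign are vacuous,
and we use the same type for both signs. This proves the claim.
\end{proof}

We can now state what we have learnt in a form which no longer mentions
the grammar.

\begin{theorem}\label{dynamics}
Let $G$ be a co-context-free group with a one-ended subgroup, and let
$x \in G$ have infinite order. Then there are a positive power $t$ of $x$
and a finite set $J$ of infinite subgroups, each normalised by $t$ and
meeting $\langle x \rangle$ trivially, with the following properties.
\begin{itemize}
\item[(i)] Let $T \in J$, $u \in G$ and $\epsilon = \pm 1$. Either
$t \in T^u$, or there is $T' \in J$ each of whose elements lies in
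$T^{u t^{\epsilon n}}$ for all sufficiently large $n$.
\item[(ii)] Suppose that $z \in G$ lies in every member of $J$. Then
there are an integer $m \geq 1$ and a faithful right action of $G$ such
that, for each point $p$ not fixed by $t$, any two integers $i$ for which
$z$ moves $pt^i$ differ by less than $2m$.
\end{itemize}
\end{theorem}
\begin{proof}
Choose generators as in Section~\ref{oneended}, including $x$ among them.
Let $J$ be the set of types which belong to every forced family. Its
members are infinite by Proposition~\ref{large}. As there are finitely
many types, Corollary~\ref{filter} provides a forced family $\cP$ which
contains no type outside $J$.

For (i), suppose that $t \notin T^u$. We treat $\epsilon = 1$, the other
sign being similar. By Proposition~\ref{window} and
Corollary~\ref{filter}, we have $T^u \in \cQ(\cP,\Phi,N)$ for all $\Phi$
and $N$. Fix $\Phi$, and let $N$ tend to infinity along a sequence on
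which $T_+$ and $T_-$ are constant, and $i_0$ is either bounded above or
tends to $+\infty$. Taking $T' = T_+$ in the first case and $T' = T_-$ in
the second, we get $\Phi \cap T' \subseteq T^{ut^n}$ for all large $n$.
Since $J$ is finite, one $T'$ serves for an exhausting sequence of sets
$\Phi$.

For (ii), let $m$ be given by Proposition~\ref{window} for
$\Phi = \{z\}$, and let $g \neq 1$. The subgroups of $G$ form a compact
subspace of $\{0,1\}^G$. Consider the conditions $g \notin K$ and
$$K^u \in \cQ(\cP,\{z\},N) \qquad (u \in G, \ N \geq 1).$$
Each depends on the membership in $K$ of finitely many elements, and so
defines a closed set. Any finitely many can be satisfied together, by
Corollary~\ref{filter} and Proposition~\ref{omit}. Hence some $K$
satisfies them all. In the action on the right cosets of $K$, the
stabiliser of $Kut^i$ is $K^{ut^i}$. So this action has the stated
property, and $g$ acts non-trivially. We take the disjoint union of these
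actions over all $g \neq 1$.
\end{proof}

\section{Acylindrically Hyperbolic Groups}\label{hyperbolic}

In this section we show that the conclusion of Theorem~\ref{dynamics} is
incompatible with Proposition~\ref{pingpong}. We begin by finding a
suitable element $z$.

\begin{proposition}\label{common}
Let $x$ and $E$ be as in Proposition~\ref{pingpong}, and suppose that $t$
and $J$ satisfy the conclusion of Theorem~\ref{dynamics}. Then some
element of $G \setminus E$ lies in every member of $J$.
\end{proposition}
\begin{proof}
We may assume that $J$ is non-empty. Call a non-empty set $F \subseteq J$
\emph{compatible} if $\bigcap F$ is infinite. This is equivalent to
$\bigcap F \not\subseteq E$. Indeed, each member of $J$ has finite
intersection with $E$, while by Proposition~\ref{pingpong} an element
outside $E$ has infinitely many conjugates under $\langle t \rangle$.
Singletons are compatible, and we must show that $J$ is.

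Let $\cS$ be the set of maps $\theta : J \to J$, written on the right,
such that for every finite $\Phi \subseteq G$ there is $g \in G$ with
$$\Phi \cap T\theta \subseteq T^g \quad \text{for all } T \in J.$$
This is a monoid: if $g_2$ serves for $\theta_2$ and $\Phi$, and $g_1$
for $\theta_1$ and $g_2 \Phi g_2^{-1}$, then $g_1 g_2$ serves for
$\theta_1\theta_2$ and $\Phi$. If $\theta \in \cS$ and
$F \subseteq J\theta$ is compatible, then so is $F\theta^{-1}$, because
its intersection contains a conjugate of every finite subset of
$\bigcap F$.

We claim that for each compatible $F$ there is
$u \in (\bigcap F) \setminus E$ such that $t \notin T^u$ for all
$T \in J$. We may enlarge $F$ to a maximal compatible set. Take any
$u \in (\bigcap F) \setminus E$, suppose that $t \in T^u$, and consider
the commutator
$$(u t^n u^{-1}) \, t^n \, (u t^{-n} u^{-1}) \, t^{-n}.$$
It lies in $T$, since $utu^{-1} \in T$ and $t$ normalises $T$. It lies in
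each $T' \in F$, since $u \in T'$ and $\langle t \rangle T'/T'$ is
abelian. For large $n$ it lies outside $E$. By maximality $T \in F$, so
that $T^u = T$, which does not contain $t$. This contradiction proves the
claim.

For such a $u$ and either sign $\epsilon$, Theorem~\ref{dynamics}(i)
gives a map $T \mapsto T'$ belonging to $\cS$. We may take it to fix
every member of $F$, and we say that it is \emph{induced} by
$(u,\epsilon)$.

Now consider the pairs $(\theta, I)$ in which $\theta \in \cS$ has image
of least possible size and $I \subseteq J\theta$ is compatible. Choose
one with $|I|$ as large as possible. If $I = J\theta$ then $J$ is
compatible, and we are done. Otherwise choose
$T_0 \in J\theta \setminus I$, and put
$$F_1 = I\theta^{-1}, \qquad F_2 = \{T_0\}\theta^{-1}.$$
These sets are disjoint and compatible. For any $\sigma \in \cS$,
minimality implies that $\theta$ maps $J\theta\sigma$ bijectively onto
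$J\theta$. Thus $J\theta\sigma$ has exactly $|I|$ members in $F_1$ and
one in $F_2$.

Apply the claim to obtain elements $a$ for $F_1$ and $b$ for $F_2$. Let
$\phi$ be induced by $(a,-1)$, and $\psi$ by $(b,1)$. Choose $k \geq 1$
with $\psi^k$ idempotent, and put $J' = J\theta\psi^k$ and
$I' = J' \cap F_1$. Then $|I'| = |I|$, and $\psi^k$ fixes each member of
$I'$. Also some $U \in J'$ has $U\phi \in F_2$, and $U \notin I'$ because
$\phi$ fixes $F_1$. We shall contradict the choice of $I$ by showing that
$I' \cup \{U\}$ is compatible.

Fix $n$ so large that $\alpha = a^{-1} t^n a t^{-n}$ lies outside $E$.
Note that $\alpha \in \bigcap F_1$ and $U^{a\alpha} = U^{at^{-n}}$. Let
$$\beta = (t^{-n_1} b t^{n_1}) \cdots (t^{-n_k} b t^{n_k}), \qquad
\gamma = \alpha \beta \alpha^{-1} \beta^{-1},$$
where $n_k$, $n_{k-1} - n_k$, \dots, $n_1 - n_2$ are chosen sufficiently
large, in that order.

Since $b \in U\phi$, we have $b \in U^{at^{-j}}$ for all large $j$. So
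every factor of $\beta$ lies in both $U^a$ and $U^{a\alpha}$, and hence
$\gamma \in U^a$.

If $T \in I'$ then $\alpha \in T = T\psi^k$, and
$$T^\beta = T^{b t^{n_1-n_2} \cdots b t^{n_{k-1}-n_k} b t^{n_k}}.$$
Taking $n_k$ large puts $(bt^{n_k}) \alpha (bt^{n_k})^{-1}$ in
$T\psi^{k-1}$. Taking $n_{k-1}-n_k$ large then puts the next conjugate in
$T\psi^{k-2}$, and so on. After $k$ steps we have $\alpha \in T^\beta$,
and hence $\gamma \in T$.

Since $a \in \bigcap I'$, it follows that $a \gamma a^{-1}$ lies in $U$
and in every member of $I'$. Finally,
$$a \gamma a^{-1} = (a\alpha) \, \beta \, \alpha^{-1} \, \beta^{-1} \,
a^{-1}$$
is a product in which the fixed elements $a\alpha$, $b^{\pm 1}$,
$\alpha^{-1}$ and $a^{-1}$ of $G \setminus E$ alternate with large powers
of $x$. By Proposition~\ref{pingpong} it lies outside $E$. Thus
$I' \cup \{U\}$ is compatible, as required.
\end{proof}

The last ingredient is an elementary fact about permutations, which we
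again write on the right.

\begin{proposition}\label{law}
Let $z$ and $\tau$ be permutations of a set, and put
$z_i = \tau^i z \tau^{-i}$. Suppose that each point moved by $\tau$ is
moved by $z_i$ for at most one $i$. Then $e = z_1 z_2^{-1}$ and
$f = z_3 z_4^{-1}$ satisfy $(efe^{-1}f^{-1})^3 = 1$.
\end{proposition}
\begin{proof}
Let $Z$ be the set of fixed points of $\tau$, and let $U_i$ be the set of
points outside $Z$ moved by $z_i$. The sets $U_i$ are disjoint, and
$Z \cup U_i$ is invariant under $z_i$. For $p \in Z \cup U_i$, let $r(p)$
be the first term of $p, pz_i^{-1}, pz_i^{-2}, \dots$ which lies in $Z$.
Put $r(p) = \infty$ if there is no such term, or if $p$ lies in none of
these sets. As $\tau^{-1} z_{i+1} = z_i \tau^{-1}$, we have
$r(p\tau^{-1}) = r(p)$ for all $p$.

We check that $e$ preserves $r$. If $p \in Z \cup U_1$ and
$pz_1 \in U_1$, then $pe = pz_1$. If $p \in Z \cup U_1$ and $pz_1 \in Z$,
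then $pe = pz_1\tau^{-1}z_2^{-1} = p\tau^{-1}$. If $p \in U_2$, then
$pe = pz_2^{-1}$. All other points are fixed by $e$, and in each case
$r(pe) = r(p)$. The same argument applies to $f$.

Any point moved by both $e$ and $f$ lies in $Z$, and each fibre of $r$
contains at most one point of $Z$. Two permutations whose supports share
at most one point have commutator either trivial or a $3$-cycle. Applying
this on each fibre gives the result.
\end{proof}

Our main theorem now follows quickly.

\begin{theorem}\label{main}
A finitely generated acylindrically hyperbolic group with a one-ended
subgroup is not co-context-free.
\end{theorem}
\begin{proof}
Suppose that $G$ is such a group and is co-context-free. Choose $x$ and
$E$ by Proposition~\ref{pingpong}, then $t$ and $J$ by
Theorem~\ref{dynamics}, and then $z \notin E$ by
Proposition~\ref{common}. Take $m$ and a faithful action as in
Theorem~\ref{dynamics}(ii).

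For every $n \geq 2m$, Proposition~\ref{law} applies to $z$ and
$\tau = t^n$. Since the action is faithful, the relation
$$\left( z_1 z_2^{-1} z_3 z_4^{-1} z_2 z_1^{-1} z_4 z_3^{-1} \right)^3
= 1$$
holds in $G$. Consecutive factors on the left have different subscripts.
So apart from a power of $x$ at each end, the left-hand side is a product
of $24$ terms $z^{\pm 1}$, separated by powers of $x$ whose exponents
have absolute value at least $n$. For large $n$ it lies outside $E$ by
Proposition~\ref{pingpong}, which is a contradiction.
\end{proof}

\begin{corollary}\label{classify}
Let $G$ be a finitely generated acylindrically hyperbolic group. Suppose
that $G$ is accessible, for example that it is finitely presented or that
its finite subgroups have bounded order. Then the following are
equivalent:
\begin{itemize}
\item[(i)] $G$ is co-context-free;
\item[(ii)] $G$ is virtually free;
\item[(iii)] $G$ has context-free word problem;
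\item[(iv)] $G$ embeds in Thompson's group $V$.
\end{itemize}
\end{corollary}
\begin{proof}
Theorem~\ref{main} and accessibility show that (i) implies (ii).
Conditions (ii) and (iii) are equivalent by \cite{MS,Dunwoody}. The class
of groups embedding in $V$ contains the finitely generated free groups
and is closed under passing to finite index overgroups (see \cite{BMN}),
so (ii) implies (iv). Finally, (iv) implies (i) by \cite{LS,HRRT}.
\end{proof}

\begin{corollary}
A finitely generated subgroup of a word-hyperbolic group is
co-context-free if and only if it is virtually free. In particular, no
co-context-free group contains the fundamental group of a closed
hyperbolic surface.
\end{corollary}
\begin{proof}
A word-hyperbolic group acts acylindrically on its Cayley graph, and its
finite subgroups have bounded order. By Theorem~\ref{osin}, a finitely
generated subgroup is either virtually cyclic, and so both virtually free
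and co-context-free, or else satisfies the hypotheses of
Corollary~\ref{classify}. The second statement follows because closed
hyperbolic surface groups are word-hyperbolic and one-ended.
\end{proof}

Holt, Rees, R\"over and Thomas \cite{HRRT} conjectured that the
co-context-free groups are not closed under free products. For accessible
factors we can say exactly when a free product is co-context-free.

\begin{corollary}
Let $A$ and $B$ be non-trivial accessible groups. Then $A * B$ is
co-context-free if and only if $A$ and $B$ are both virtually free.
\end{corollary}
\begin{proof}
If both factors are virtually free then so is $A * B$. Otherwise $A * B$
has a one-ended subgroup, and so is not virtually cyclic. It acts
acylindrically on its Bass--Serre tree with unbounded orbits, so
Theorems~\ref{osin} and~\ref{main} apply.
\end{proof}

The one-ended subgroup was used only in Proposition~\ref{large}. Among
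finitely generated acylindrically hyperbolic groups, our results
therefore leave undecided only inaccessible groups with no one-ended
subgroup. We do not know whether such a group can be co-context-free.

\begin{thebibliography}{99}

\bibitem{BBIP}
A.~Bishop, C.~Bodart, L.~Issini and D.~Perego.
Period growth and co-context-free groups.
arXiv:2601.13058, 2026.

\bibitem{BMN}
C.~Bleak, F.~Matucci and M.~Neunh\"offer.
Embeddings into Thompson's group $V$ and co$\mathcal{CF}$ groups.
\emph{J. London Math. Soc. (2)}, 94:583--597, 2016.

\bibitem{BS}
C.~Bleak and O.~Salazar-D\'iaz.
Free products in R.~Thompson's group $V$.
\emph{Trans. Amer. Math. Soc.}, 365:5967--5997, 2013.

\bibitem{BDPR}
C.~Bodart, D.~D'Angeli, D.~Perego and E.~Rodaro.
A graph-theoretical characterisation of subgroups of Thompson's group $V$.
arXiv:2608.02111, 2026.

\bibitem{Dunwoody}
M.~J. Dunwoody.
The accessibility of finitely presented groups.
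\emph{Invent. Math.}, 81:449--457, 1985.

\bibitem{Gromov}
M.~Gromov.
Hyperbolic groups.
In \emph{Essays in Group Theory}, pages 75--263. Springer, 1987.

\bibitem{HRRT}
D.~F. Holt, S.~Rees, C.~E. R\"over and R.~M. Thomas.
Groups with context-free co-word problem.
\emph{J. London Math. Soc. (2)}, 71:643--657, 2005.

\bibitem{Jaspars}
H.~Jaspars.
On context-free subgroups and R.~Thompson's group $V$.
arXiv:2608.01168, 2026.

\bibitem{KPS}
A.~Karrass, A.~Pietrowski and D.~Solitar.
Finite and infinite cyclic extensions of free groups.
\emph{J. Austral. Math. Soc.}, 16:458--466, 1973.

\bibitem{LS}
J.~Lehnert and P.~Schweitzer.
The co-word problem for the Higman--Thompson group is context-free.
\emph{Bull. London Math. Soc.}, 39:235--241, 2007.

\bibitem{Linnell}
P.~A. Linnell.
On accessibility of groups.
\emph{J. Pure Appl. Algebra}, 30:39--46, 1983.

\bibitem{MS}
D.~E. Muller and P.~E. Schupp.
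Groups, the theory of ends, and context-free languages.
\emph{J. Comput. System Sci.}, 26:295--310, 1983.

\bibitem{Ogden}
W.~Ogden.
A helpful result for proving inherent ambiguity.
\emph{Math. Systems Theory}, 2:191--194, 1968.

\bibitem{Osin}
D.~Osin.
Acylindrically hyperbolic groups.
\emph{Trans. Amer. Math. Soc.}, 368:851--888, 2016.

\bibitem{RK}
E.~Render and M.~Kambites.
Rational subsets of polycyclic monoids and valence automata.
\emph{Inform. and Comput.}, 207:1329--1339, 2009.

\end{thebibliography}

\end{document}
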